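\documentclass[11pt, reqno]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathbb W}
\newcommand{\E}{\mathbf E}
\newcommand{\prob}{\mathbf P}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\De}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
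\DeclareMathOperator{\tr}{tr}

\title[Melting of the planar crystal with dislocations]{The melting criterion of the planar crystal with dislocations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ariza--Ortiz model on the triangular lattice, a harmonic crystal whose dislocations are in thermal equilibrium. We prove that its renormalised elastic moduli exist and that, at every temperature and core energy, either they vanish or the Young modulus in thermal units is at least $16\pi$. This is the universal bound predicted by Kosterlitz, Thouless, Halperin, Nelson and Young. When the moduli vanish, and in particular whenever the bare Young modulus is at most $16\pi$, the system is hexatic: positional correlations decay exponentially and orientational correlations lie between two power laws. Throughout this phase the rescaled Airy stress function converges to the continuum membrane model.
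\end{abstract}

\maketitle

\section{Introduction}

This article is about the melting of a two-dimensional crystal, in the lattice model of Ariza and Ortiz \cite{AO}. Let $e_1=(1,0)$, let $e_2,e_3$ be its rotations by $2\pi/3$ and $4\pi/3$, and let $\T=\Z e_1+\Z e_2$ be the triangular lattice. Each edge $e$ is oriented so that its direction $\vec e$ is one of $e_1,e_2,e_3$. A \emph{form} $w$ assigns to each edge a vector $w(e)\in\R^2$, the distortion of that bond. An example is the gradient $du(e)=u(x+e_i)-u(x)$, $e=(x,x+e_i)$, of a displacement $u$. For a triangle $t$, the triple $w_t\in(\R^2)^3$ lists the values of $w$ on the sides of $t$ of direction $e_1,e_2,e_3$. Given $\beta,\kappa>0$, a triple $W$ and a finite set $\Lambda$ of triangles, put
\[
b(W):=\sum_{i=1}^3W_i,\qquad Q(W):=\frac\beta2\sum_{i=1}^3(W_i\cdot e_i)^2+\kappa|b(W)|^2,\qquad Q_\Lambda(w):=\sum_{t\in\Lambda}Q(w_t).
\]
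A vertex or an edge is \emph{interior} if all triangles containing it belong to $\Lambda$. The configuration space is the group
\[
G(\Lambda):=\{du-\sigma\},
\]
where $u$ is $\R^2$-valued and vanishes off the interior vertices, and the slip $\sigma$ is a $\T$-valued form vanishing off the interior edges. The form $w=du-\sigma$ determines $u$ modulo $\T$. Haar measure on $G(\Lambda)$ amounts to integrating each $u(x)$ uniformly over $\R^2/\T$ and summing each $w(e)$, $e$ interior, over $du(e)+\T$. The Gibbs measure is
\begin{equation}\label{eq:gibbs}
\prob_\Lambda(\mathrm dw):=\frac1{Z_\Lambda}\e^{-Q_\Lambda(w)/2}\De w
=\frac1{Z_\Lambda}\exp\Big(-\frac\beta2\sum_e s_e^2-\frac\kappa2\sum_t|q_t|^2\Big)\De w .
\end{equation}
Here $s_e:=w(e)\cdot\vec e$ is the elongation of the bond $e$, and $q_t:=\pm b(w_t)\in\T$, with the plus sign for upward triangles, is the Burgers vector in $t$. Thus $\beta$ is the inverse temperature and $\kappa/2$ is the core energy of an elementary dislocation in thermal units.

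Kosterlitz and Thouless \cite{KT} proposed that such a crystal melts when its dislocations unbind. If $Y$ is the Young modulus in thermal units, a dislocation in a sample of size $L$ costs energy $(Y/8\pi)\log L$ and gains entropy $2\log L$. Nelson and Halperin \cite{NH} and Young \cite{Young} turned this into a renormalisation group theory, with two central predictions. The first is that a solid must satisfy
\begin{equation}\label{eq:KTHNY}
Y\ge16\pi,
\end{equation}
where $Y$ is the macroscopic modulus, softened by bound dislocation pairs. The second is that the unbinding leads to a \emph{hexatic} phase, with short-range positional order and quasi-long-range orientational order.

Rigorous results on these models concern low temperature. In three dimensions, Bauerschmidt, Conache, Heydenreich, Merkl and Rolles \cite{BCHMR} proved orientational order for a mesoscopic model. Giuliani and Theil \cite{GT} proved positional order for the Ariza--Ortiz model. They note that screening is unproved for it even at high temperature, and they propose the study of the planar model \eqref{eq:gibbs}. Recently Cipriani, Dan and Hazra \cite{CDH26} adapted the method of Fr\"ohlich and Spencer \cite{FS} to the integer-valued membrane model, in a regime which is dual to a very cold crystal.

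More is known about vortices, the scalar analogue of dislocations. Debye screening holds in dilute high-temperature regimes \cite{BF,Yang} and for the Coulomb gas dual to the disordered Villain model \cite{DL}. Chayes \cite{Chayes} and Lammers \cite{Lammers} proved that the stiffness of the XY model, respectively the effective temperature of height functions, has a jump, without the sharp constant. These last arguments rest on positive association and percolation representations, which are not available for the elastic model. To our knowledge neither \eqref{eq:KTHNY} nor any jump of the elastic moduli has been proved.

We obtain the following results, for every core energy $\kappa>0$.
\begin{itemize}[label=$\spadesuit$,leftmargin=*]
\item The free energy of a sample of size $N$ under a strain of order $1/N$ converges to a quadratic form, which defines the renormalised moduli. Either they vanish or \eqref{eq:KTHNY} holds (Theorem~\ref{thm:main}). Hence there is a melting point, at which $Y$ jumps by at least $16\pi$, and the crystal has melted whenever its bare modulus $2\beta/\sqrt3$ is at most $16\pi$ (Corollary~\ref{cor:melting}).

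The proof follows the weight $y_N$ of one excess dislocation in a sample of size $N$. If $y_N$ does not tend to zero, dislocations relax a strain at linear cost, which is compatible with a quadratic free energy only if the moduli vanish. If $y_N\to0$, the energy--entropy argument becomes a rigorous inequality between $y_{LN}$ and $y_N$.

\item Whenever the moduli vanish, positional correlations decay exponentially and orientational correlations lie between two powers of the distance (Theorem~\ref{thm:hexatic}). So the model is hexatic at every temperature above the melting point.

\item In the same phase the Airy function of the stress created by the dislocations converges, in the space of continuous functions, to the continuum membrane model (Theorem~\ref{thm:airy}). Its normalisation does not depend on $\kappa$, which expresses perfect screening.
\end{itemize}

The passage to the continuum in Theorem~\ref{thm:airy} follows the idea by which Cipriani, Dan and Hazra \cite{CDH} found the scaling limit of the membrane model, building on Thom\'ee \cite{Thomee}. Having no random walk representation, one treats the lattice energy as a finite difference scheme. One inserts a continuum solution and controls the errors by a discrete Sobolev estimate. Applied to the bare energy, this identifies the limit of the stress function. The constant $16\pi$ comes from the energy of the classical edge dislocation, discretised in Appendix~\ref{app}. Our measure is not Gaussian, and what lets us compare it with Gaussian ones is an inequality of Regev and Stephens-Davidowitz \cite{RSD}, which was used for height functions in \cite{AHPS} and in \cite{CDH26}.

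Two questions are not settled here.
\begin{itemize}[leftmargin=*]
\item Is $Y$ equal to $16\pi$ at the melting point? This is expected for large $\kappa$, while for small $\kappa$ the transition may be of first order. We prove only the inequality.
\item What is the exact exponent of the orientational correlations in the hexatic phase?
\end{itemize}

\subsection*{Structure of the paper}
Section~\ref{sec:moduli} constructs the moduli and proves the universal bound. Section~\ref{sec:hexatic} deals with correlations in the melted phase and Section~\ref{sec:airy} with the stress function. Appendix~\ref{app} estimates the energy of a discretised dislocation.

\subsection*{Notation}
Constants $c,C>0$ may depend on $\beta$ and $\kappa$ and may change from line to line. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for $\ell^2$ products and norms, and $A(\cdot,\cdot)$ for the bilinear form of a quadratic form $A$. The rotation by $\pi/2$ is $J$, and $\T^*:=\{k:k\cdot\T\subset2\pi\Z\}$. A $2\times2$ matrix $F$ is identified with the triple $(Fe_1,Fe_2,Fe_3)$ and with the form $e\mapsto F\vec e$. The matrices are exactly the triples with $b=0$, and the kernel of $Q$ is $\R J$. In particular $Q_\Lambda$ is positive definite on forms vanishing off the interior edges. The traceless symmetric part of $F$ is $F^\circ$.

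\section{The universal bound on the Young modulus}\label{sec:moduli}

\subsection{Description of the limiting moduli}
Let $T_N$ be the upward triangle of side $N$ with corners $0$, $Ne_1$, $N(e_1+e_2)$, viewed as a set of $N^2$ unit triangles. Let $\W:=\{W\in(\R^2)^3:b(W)\in\T\}$, and call a form \emph{admissible} if all its triples lie in $\W$. For $W\in\W$ let $\Omega_N(W)$ be the set of admissible forms on $T_N$ that equal $W_i/N$ on every edge of the side parallel to $e_i$, for $i=1,2,3$.

Since $T_N$ is simply connected, $\Omega_N(0)=G(T_N)$. The set $\Omega_N(W)$ is a coset of this group. Its elements have total Burgers vector $b(W)$, and every family $(q_t)$ with this sum occurs, as one sees by solving for $w$ along a spanning tree of the dual graph. Define
\[
\Theta_N(W):=\int_{\Omega_N(W)}\e^{-Q_{T_N}(w)/2}\De w\Big/\int_{\Omega_N(0)}\e^{-Q_{T_N}(w)/2}\De w .
\]
By the reflection $x\mapsto-x$, a downward triangle gives the same function. For a matrix $F$, the number $-\log\Theta_N(F)$ is the free energy needed to displace the boundary by $x\mapsto Fx/N$.

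\begin{theorem}[Universal bound]\label{thm:main}
Let $\beta,\kappa>0$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item There are $B\in[0,\sqrt3\beta/2)$ and $\mu\in[0,\sqrt3\beta/4)$ such that for every matrix $F$
\begin{equation}\label{eq:hooke}
\lim_{N\to\infty}\Theta_N(F)=\e^{-S(F)/2},\qquad S(F):=\frac{\sqrt3}4\Big(B(\tr F)^2+2\mu|F^\circ|^2\Big).
\end{equation}
\item Let $Y:=4B\mu/(B+\mu)$, with $Y:=0$ if $B=\mu=0$. Then
\[
\text{either}\quad B=\mu=0\qquad\text{or}\quad Y\ge16\pi .
\]
\end{enumerate}
\end{theorem}

The factor $\sqrt3/4$ is the area of $T_1$, so $B$, $\mu$ and $Y$ are the usual bulk, shear and Young moduli in thermal units. Without dislocations one would have $S=Q$, that is, $B=\sqrt3\beta/2$, $\mu=\sqrt3\beta/4$ and $Y=2\beta/\sqrt3$. We say that the crystal has \emph{melted} if $B=\mu=0$. The bulk modulus vanishes too because the dislocations of this model can climb as well as glide.

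\begin{corollary}\label{cor:melting}
Fix either $\kappa$ or the ratio $\kappa/\beta$. There is $\beta_m\in(8\sqrt3\,\pi,\infty)$ such that the crystal has melted for $\beta<\beta_m$, while $Y\ge16\pi$ for $\beta\ge\beta_m$.
\end{corollary}

The corollary is proved in Section~\ref{sec:cor}. The finiteness of $\beta_m$ is deduced there from \cite{CDH26}.

\subsection{Gaussian measures on closed groups}
Let $G$ be a closed subgroup of a finite-dimensional real vector space $V$. Let $A\ge0$ be a quadratic form on $V$ which is positive definite on the span of $G$. Write $\E_{G,A}$ for expectation under the probability measure proportional to $\e^{-A(w)/2}\De w$ on $G$, and set
\begin{align}
\Theta_{G,A}(\xi)&:=\frac{\int_G\e^{-A(w+\xi)/2}\De w}{\int_G\e^{-A(w)/2}\De w}=\e^{-A(\xi)/2}\,\E_{G,A}\big[\e^{-A(w,\xi)}\big],\label{eq:theta}\\
R_{G,A}(\xi)&:=-\frac{\mathrm d^2}{\mathrm d\tau^2}\Big|_{\tau=0}\log\Theta_{G,A}(\tau\xi)=A(\xi)-\E_{G,A}\big[A(w,\xi)^2\big].\notag
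\end{align}

\begin{fact}[{\cite[Theorem~2.1 and Proposition~4.2]{RSD}}]\label{fact:RSD}
Let $G$ be a lattice of full rank and let $A\le A'$ be positive definite. Then $\Theta_{G,A'}\le\Theta_{G,A}$, and $\Theta=\Theta_{G,A}$ satisfies
\begin{equation}\label{eq:RSD}
\Theta(\xi+\zeta)\,\Theta(\xi-\zeta)\ge\Theta(\xi)^2\,\Theta(\zeta)^2,\qquad\xi,\zeta\in V.
\end{equation}
\end{fact}

We need the following consequences for general $G$ and $A$.

\begin{lemma}\label{lem:gauss}
Let $G'\subset G$ be a closed subgroup, let $A'\ge A$, and let $\ell$ be a linear functional.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{g:a} $\Theta_{G,A}$ is even and positive definite, takes values in $(0,1]$, and satisfies \eqref{eq:RSD}.
\item\label{g:b} $0\le R_{G,A}\le A$ and $\Theta_{G,A}\ge\exp(-R_{G,A}/2)$.
\item\label{g:c} $\Theta_{G',A'}\le\Theta_{G,A}$, and hence $R_{G,A}\le R_{G',A'}$.
\item\label{g:d} $\exp(-\E_{G,A}[\ell^2]/2)\le\E_{G,A}[\cos\ell]\le\E_{G',A'}[\cos\ell]$.
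\item\label{g:e} If $\ell^2\le KA$ on the span of $G$, then $\E_{G,A}[\e^{\ell}]\le\e^{K/2}$ and $\E_{G,A}[\ell^2]\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a suitable basis $G=\R^{n_1}\times\Z^{n_2}\times\{0\}^{n_3}$. Replace $G$ by $k^{-1}\Z^{n_1}\times\Z^{n_2}\times k\Z^{n_3}$ and $A$ by $A+\delta|\cdot|^2$. Letting $k\to\infty$ and then $\delta\to0$, we recover $\Theta_{G,A}$ pointwise. So Fact~\ref{fact:RSD} extends to our setting. So does positive definiteness, which for lattices follows from Poisson summation. This proves \ref{g:a} and the monotonicity in $A$.

Taking $\zeta=\xi$ in \eqref{eq:RSD} and iterating gives $\Theta(\xi)\ge\Theta(2^{-k}\xi)^{4^k}$, and \ref{g:b} follows as $k\to\infty$.

For the monotonicity in $G$ we argue as in \cite[Proposition~4.3]{RSD}. Put $\Theta'=\Theta_{G',A}$. By symmetry and \eqref{eq:RSD},
\begin{equation}\label{eq:amgm}
\int_{G/G'}\Theta'(w+\xi)\De w=\int_{G/G'}\frac{\Theta'(w+\xi)+\Theta'(w-\xi)}2\De w\ge\Theta'(\xi)\int_{G/G'}\Theta'(w)\De w .
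\end{equation}
The ratio of the first integral to the last is $\Theta_{G,A}(\xi)$, which proves \ref{g:c}.

For the last two items we may assume that $G$ spans $V$. Let $A^*$ be the dual form on $V^*$ and $G^\perp:=\{\ell:\ell(G)\subset2\pi\Z\}$. Poisson summation gives
\begin{equation}\label{eq:poisson}
\E_{G,A}[\cos\ell]=\Theta_{G^\perp,A^*}(\ell).
\end{equation}
Since $G^\perp\subset(G')^\perp$ and $(A')^*\le A^*$, item \ref{g:d} follows from \ref{g:b} and \ref{g:c}. In \ref{g:e} we have $\ell=-A(\cdot,\xi)$ with $A(\xi)\le K$, and we use \eqref{eq:theta}, $\Theta_{G,A}\le1$ and $R_{G,A}\ge0$.
\end{proof}

We abbreviate $R_\Lambda:=R_{G(\Lambda),Q_\Lambda}$. Note that $\Theta_N(W)=\Theta_{G(T_N),Q_{T_N}}(\xi)$ for any $\xi\in\Omega_N(W)$, and that $W\mapsto\Omega_N(W)$ is additive. Hence $\Theta_N$ has the properties in \ref{g:a} on the group $\W$. In particular
\begin{equation}\label{eq:basic}
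\Theta_N(W+W')\ge\Theta_N(W)^2\,\Theta_N(W')^2,\qquad\Theta_N(F)\ge\e^{-Q(F)/2},
\end{equation}
the second bound by \ref{g:b}, because $F/N\in\Omega_N(F)$ and $Q_{T_N}(F/N)=Q(F)$.

Next we coarse-grain. Let $N\Lambda$ be the set of unit triangles in the dilation of $\Lambda$ by $N$. For a form $w$ on $N\Lambda$ let $\bar w(e)$ be the sum of $w$ over the $N$ edges composing the dilated edge $Ne$. Let $G_N(\Lambda)$ be the group of admissible forms on $N\Lambda$ which are constant along every $Ne$ and satisfy $\bar w\in G(\Lambda)$.

If $w\in G_N(\Lambda)$ and $\bar w\equiv du$ modulo $\T$, then integrating $w$ inside each block $Nt$ extends $u(\cdot/N)$ to all vertices, modulo $\T$. The extension vanishes on $Ne$ when $e$ is not interior. So $G_N(\Lambda)$ is a closed subgroup of $G(N\Lambda)$. The map $w\mapsto\bar w$ sends it onto $G(\Lambda)$, with kernel $\prod_{t\in\Lambda}G(Nt)$.

\begin{lemma}\label{lem:coarse}
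Let $L,N\ge1$ and $W\in\W$. Then
\begin{equation}\label{eq:product}
\Theta_{LN}(W)\ge\prod_{t\in T_L}\Theta_N(\xi_t)\qquad\text{for every }\xi\in\Omega_L(W).
\end{equation}
Moreover, for every quadratic form $P\ge0$ on the forms of $T_L$,
\begin{equation}\label{eq:coarse}
\Theta_{LN}(W)\ge\frac{\int_{\Omega_L(W)}f_N(\omega)\De\omega}{\int_{\Omega_L(0)}f_N(\omega)\De\omega},\qquad f_N(\omega):=\e^{-P(\omega)/2}\prod_{t\in T_L}\Theta_N(\omega_t).
\end{equation}
\end{lemma}

\begin{proof}
Given $\xi\in\Omega_L(W)$, choose an element of $\Omega_N(\xi_t)$ in each block. These fit together to a form $\xi'\in\Omega_{LN}(W)$. Apply Lemma~\ref{lem:gauss}\ref{g:c} at $\xi'$. The subgroup $\prod_tG(Nt)$ gives \eqref{eq:product}. The subgroup $G_N(T_L)$ with the form $Q_{T_{LN}}(w)+P(\bar w)$ gives \eqref{eq:coarse}, on integrating first over the kernel of $w\mapsto\bar w$.
\end{proof}

\subsection{Proof of the universal bound (Theorem~\ref{thm:main})}

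\subsubsection{Convergence of the free energy}
The argument combines subadditivity for affine boundary data, familiar from homogenisation \cite{DM}, with a block central limit theorem in the manner of Newman \cite{Newman}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Fix $F$ and let $X_N:=Q_{T_N}(w,F/N)$ under $\prob_{T_N}$. This variable is symmetric. Denote by $v_N$ its variance and by $\varphi_N$ its characteristic function. By Lemma~\ref{lem:gauss}\ref{g:e},
\begin{equation}\label{eq:subg}
v_N\le Q(F),\qquad\E[\e^{\tau X_N}]\le\e^{\tau^2Q(F)/2},\quad\tau\in\R .
\end{equation}
Let $n\ge N$ and $L=\lfloor n/N\rfloor$. The triangle $T_n$ contains $L^2$ blocks of side $N$. On the subgroup $\prod_{t\in T_L}G(Nt)$ of $G(T_n)$, the variable $X_n$ is $N/n$ times a sum of $L^2$ independent copies of $X_N$. Hence Lemma~\ref{lem:gauss}\ref{g:d} yields
\begin{equation}\label{eq:sandwich}
\e^{-\tau^2v_n/2}\le\varphi_n(\tau)\le\varphi_N(\tau N/n)^{L^2}.
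\end{equation}
Expanding the second inequality at $\tau=0$ gives $v_n\ge(LN/n)^2v_N$. Therefore $v_n\to v:=\sup_Nv_N$. Letting $n\to\infty$ and then $N\to\infty$ in \eqref{eq:sandwich}, we find $\varphi_n(\tau)\to\e^{-\tau^2v/2}$. By \eqref{eq:subg} the Laplace transforms converge as well, and \eqref{eq:theta} gives
\[
\Theta_n(F)=\e^{-Q(F)/2}\,\E[\e^{-X_n}]\longrightarrow\e^{-(Q(F)-v)/2}.
\]
Thus the limit in \eqref{eq:hooke} exists, and $S$ is the nonnegative quadratic form
\begin{equation}\label{eq:SN}
S=\lim_NS_N=\inf_NS_N,\qquad S_N(F):=Q(F)-v_N=R_{T_N}(F/N).
\end{equation}

Since $S\le Q$, the form $S$ depends only on the symmetric part of $F$. If $O$ is the rotation by $2\pi/3$, rotating $T_N$ about its centre shows that
\begin{equation}\label{eq:rot}
\Theta_N(OW_3,OW_1,OW_2)=\Theta_N(W_1,W_2,W_3).
\end{equation}
So $S(OFO^{-1})=S(F)$. Conjugation by $O$ fixes the trace and rotates the plane of traceless symmetric matrices by $4\pi/3$. This forces $S$ to have the shape in \eqref{eq:hooke}.

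Finally, $T_2$ has one interior edge in each direction, so $v_2>0$ unless $F$ is skew. Hence $S(F)<Q(F)$ for every symmetric $F\ne0$, which gives the strict bounds on $B$ and $\mu$.
\end{proof}

\subsubsection{The dichotomy}
Let $W^0:=(e_1,0,0)$ and
\[
y_N:=\Theta_N(W^0)\in(0,1].
\]
This is the weight of one excess dislocation in $T_N$. Theorem~\ref{thm:main}(ii) is the combination of the next two claims.

\begin{claim}\label{claim:soft}
If $\limsup_Ny_N>0$, then $B=\mu=0$.
\end{claim}

\begin{claim}\label{claim:rigid}
If $y_N\to0$, then $Y\ge16\pi$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:soft}]
Let $F$ be the matrix with triple $(e_1,-e_1,0)$ and put $c_0:=\e^{-Q(F)/2}$. Let $\xi$ be the form on $T_L$ which equals $F$ on the boundary edges and zero on the interior ones. At most $2L$ of its triples are nonzero, and each of these is $W^0$, $F$ or $F-W^0$. So $\xi\in\Omega_L(LF)$. By \eqref{eq:basic} each of the three triples has $\Theta_N\ge(c_0y_N)^2$, and \eqref{eq:product} gives $\Theta_{LN}(LF)\ge(c_0y_N)^{4L}$. Letting $N\to\infty$ we get from \eqref{eq:hooke}
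\[
\e^{-L^2S(F)/2}\ge\big(c_0\limsup_Ny_N\big)^{4L}\qquad\text{for all }L.
\]
Thus $S(F)=0$. The matrix $F$ has rank one and trace one, so $F^\circ\ne0$. Hence $B=\mu=0$.
\end{proof}

For the second claim we record a compactness statement. Every sequence of scales has a subsequence along which
\begin{equation}\label{eq:z}
z(a):=\lim\Theta_N(a,0,0)
\end{equation}
exists for all $a\in\T$. By \eqref{eq:basic}, $\T_0:=\{a:z(a)>0\}$ is a subgroup of $\T$. Since $(b(W),0,0)-W$ is a matrix, \eqref{eq:basic} also shows that along this subsequence
\begin{equation}\label{eq:vanish}
\Theta_N(W)\to0\qquad\text{whenever }b(W)\notin\T_0 .
\end{equation}

\begin{proof}[Proof of Claim~\ref{claim:rigid}]
Fix a large $L$. Let $I_L$ be the set of upward triangles of $T_L$ whose centre is at distance at least $L/10$ from the boundary, so that $|I_L|\ge cL^2$. For $t_0\in I_L$, Lemma~\ref{lem:dislocation} provides $\xi^{t_0}\in\Omega_L(W^0)$ such that
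\begin{equation}\label{eq:trial}
\xi^{t_0}_{t_0}=W^0,\qquad b(\xi^{t_0}_t)=0\ \text{ for }t\ne t_0,\qquad\frac12\sum_{t\ne t_0}S(\xi^{t_0}_t)\le\frac Y{8\pi}\log L+C .
\end{equation}

Take a sequence $N\to\infty$ along which $y_{LN}/y_N$ tends to its lower limit and the limits \eqref{eq:z} exist. By assumption $e_1\notin\T_0$. Let $G_0$ be the open subgroup of $G(T_L)$ on which all Burgers vectors lie in $\T_0$. We use \eqref{eq:coarse} with $W=W^0$ and $P(\omega)=\eta\|\omega\|^2$, where $\eta>0$.

Consider first the denominator. We have $f_N\le\e^{-\eta\|\omega\|^2/2}$, which is integrable, and $f_N\to0$ outside $G_0$ by \eqref{eq:vanish}. Also $\int_{G_0}f_N$ is bounded below uniformly in $N$, by \eqref{eq:basic} applied on the open subgroup where all $q_t$ vanish. By dominated convergence,
\[
\int_{\Omega_L(0)}f_N=(1+o(1))\int_{G_0}f_N .
\]

Consider now the numerator. The cosets $G_0+\xi^{t_0}$, $t_0\in I_L$, lie in $\Omega_L(W^0)$, and they are disjoint because $e_1\notin\T_0$. The function $f_N$ is even and satisfies \eqref{eq:RSD}, since each of its factors does. As in \eqref{eq:amgm},
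\[
\int_{G_0+\xi^{t_0}}f_N\ge f_N(\xi^{t_0})\int_{G_0}f_N .
\]
Altogether,
\[
y_{LN}\ge(1-o(1))\,y_N\sum_{t_0\in I_L}\e^{-\eta\|\xi^{t_0}\|^2/2}\prod_{t\ne t_0}\Theta_N(\xi^{t_0}_t).
\]
Let $N\to\infty$ and then $\eta\to0$. By \eqref{eq:hooke} and \eqref{eq:trial},
\[
\liminf_{N\to\infty}\frac{y_{LN}}{y_N}\ge c\,L^{2-Y/(8\pi)},
\]
with $c$ independent of $L$. If $Y<16\pi$, the right-hand side exceeds $2$ for some $L$. Then $y_{L^jN}\ge2^jy_N$ for some $N$ and all $j$. This is impossible, since $0<y_n\le1$ for all $n$.
\end{proof}

\section{Decay of correlations in the melted phase}\label{sec:hexatic}

\subsection{Description of the phase}
Positional order is measured by $\e^{\im k\cdot u(x)}$, $k\in\T^*$, which is a well-defined function of $w$. Orientational order is measured by $\e^{6\im\theta_x}$, where
\[
\theta_x:=w(x,x+e_1)\cdot Je_1
\]
is the linearised angle by which the bond $(x,x+e_1)$ has turned. Let $d_\Lambda(x)$ be the distance from $x$ to the nearest vertex which is not interior.

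\begin{theorem}[Hexatic phase]\label{thm:hexatic}
Suppose that $B=\mu=0$. There are $c,C>0$ such that for all $\Lambda$, all $x,y\in\T$ with $2\le|x-y|\le d_\Lambda(x)$ and all $k\in\T^*\setminus\{0\}$,
\begin{gather}
0<\E_\Lambda\big[\cos k\cdot(u(x)-u(y))\big]\le C\e^{-c|x-y|},\label{eq:pos}\\
|x-y|^{-C}\le\E_\Lambda\big[\cos6(\theta_x-\theta_y)\big]\le C|x-y|^{-c}.\label{eq:ori}
\end{gather}
\end{theorem}

Taking for $y$ a nearest non-interior vertex, one sees that the order parameter $\E_\Lambda[\cos k\cdot u(x)]$ of \cite{GT} decays exponentially in $d_\Lambda(x)$.

\subsection{Proof of the decay of correlations (Theorem~\ref{thm:hexatic})}
We assume $B=\mu=0$ throughout. We first find a scale at which a block hardly feels its boundary data. At that scale the coarse-grained model admits a high-temperature expansion. The passage from a finite-size condition to a cluster expansion is in the spirit of \cite{OP}.

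\subsubsection{A scale at which dislocations are free}

\begin{proposition}\label{prop:free}
Along some sequence of scales, $\Theta_N\to1$ uniformly on bounded subsets of $\W$.
\end{proposition}

\begin{proof}
Positive definiteness gives
\begin{equation}\label{eq:pd}
|\Theta_N(W+W')-\Theta_N(W)|^2\le2\big(1-\Theta_N(W')\big).
\end{equation}
By Lemma~\ref{lem:gauss}\ref{g:b} and \eqref{eq:SN}, $1-\Theta_N(F)\le S_N(F)/2\to0$ locally uniformly in the matrix $F$. So along any sequence for which the limits \eqref{eq:z} exist, $\Theta_N(W)\to z(b(W))$ locally uniformly. By \eqref{eq:rot}, $z(e_2)=z(e_1)=\lim y_N$. If this value is $1$, then $z\equiv1$ by \eqref{eq:pd}. It is therefore enough to prove that $\limsup y_N=1$.

By Claim~\ref{claim:rigid} we can choose the sequence so that $z(e_1)>0$. Then $z>0$ on all of $\T$. Apply \eqref{eq:coarse} with $W=W^0$ and $P(\omega)=\eta\|\omega\|^2+\sum_t|q_t|^2$, and let $N\to\infty$ by dominated convergence. Integrating over the gradients at fixed Burgers vectors, we obtain
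\[
\limsup_{n\to\infty}y_n\ge\frac{\sum_{q:\,\sum q_t=e_1}\e^{-\eta m(q)/2}\prod_t\nu(q_t)}{\sum_{q:\,\sum q_t=0}\e^{-\eta m(q)/2}\prod_t\nu(q_t)} .
\]
Here $\nu$ is the probability measure on $\T$ proportional to $z(a)\e^{-|a|^2/2}$, and $m(q)$ is the least value of $\|\omega\|^2$ among the forms of $\Omega_L(W^0)$, respectively $\Omega_L(0)$, with Burgers vectors $q$.

As $\eta\to0$ the ratio tends to $\nu^{*L^2}(e_1)/\nu^{*L^2}(0)$. The law $\nu$ is symmetric, has Gaussian tails and charges every point. By the local central limit theorem the last ratio tends to $1$ as $L\to\infty$.
\end{proof}

\subsubsection{The polymer expansion}
A \emph{cell} is a triangle or an edge. A \emph{polymer} $X$ is a finite nonempty set of cells which is connected through shared vertices. Two polymers are \emph{compatible} if they have no vertex in common. A \emph{cluster} $\cC$ is a finite multiset of polymers with connected union, and $|\cC|:=\sum_{X\in\cC}|X|$. We write $X\ni x$ or $\cC\ni x$ when $x$ is a vertex of one of the cells.

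\begin{fact}[{\cite{KP}, \cite[Chapter~5]{FV}}]\label{fact:KP}
There are $\varepsilon>0$ and combinatorial coefficients $\phi(\cC)$ with the following properties. For every vertex $x$,
\begin{equation}\label{eq:KP}
\sum_{\cC\ni x}|\phi(\cC)|\,(\e\varepsilon)^{|\cC|}\le1,\qquad\sum_{X\ni x}(\e^4\varepsilon)^{|X|}\le1 .
\end{equation}
If finitely many polymers carry nonzero complex weights, with $|K(X)|\le\varepsilon^{|X|}$, then the sum of $\prod K(X)$ over families of pairwise compatible polymers equals $\exp\big(\sum_\cC\phi(\cC)\prod_{X\in\cC}K(X)\big)$.
\end{fact}

We shall perturb the coarse-grained model by a form that need not be admissible. For each $N$, fix a linear map $\iota$ from triples to forms on $T_N$ such that $\iota\zeta$ has boundary values $\zeta_i/N$ and $\iota F=F/N$ for matrices $F$. Applied block by block, it sends forms on $\Lambda$ to forms on $N\Lambda$. It sends $du$ to the gradient of the piecewise affine interpolation of $u(\cdot/N)$. For $W\in\W$ and a complex triple $\zeta$ put
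\[
\Theta_N(W;\zeta):=\Theta_{G(T_N),Q_{T_N}}(\xi+\iota\zeta),\qquad\xi\in\Omega_N(W).
\]
This is an entire function of $\zeta$, and for real matrices $F$
\begin{equation}\label{eq:ext}
|\Theta_N(W;\zeta)|\le\e^{Q_{T_N}(\iota\operatorname{Im}\zeta)/2},\qquad\Theta_N(W;\zeta+F)=\Theta_N(W+F;\zeta).
\end{equation}
For $\eta>0$ and $y\in\mathbb C^2$ let
\[
g(y):=\frac{\sqrt3\,\eta}{4\pi}\e^{-\eta\,y\cdot y/2},\qquad p(y):=\sum_{a\in\T}g(y+a)=\sum_{k\in\T^*}\e^{-|k|^2/(2\eta)+\im k\cdot y}.
\]

We now fix the parameters. First choose $\eta$ so small that, for all $y\in\R^2$ and all $h\in\mathbb C^2$ with $|h|\le1$,
\begin{equation}\label{eq:eta}
|p(y+h)-1|\le\varepsilon,\qquad\sum_{y'\in y+\T}|g(y'+h)|\,\e^{\eta|y'|^2/4}\le3 .
\end{equation}
This is possible because the last expression is a Riemann sum which tends to $2$ uniformly as $\eta\to0$. Next, by Proposition~\ref{prop:free}, choose $N$ with $1-\Theta_N(W)\le(\varepsilon/54)\e^{\eta|W|^2/8}$ on all of $\W$. Finally, by \eqref{eq:ext} and Cauchy's estimate, choose $\delta\in(0,1)$ such that
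\begin{equation}\label{eq:delta}
|\Theta_N(W;\zeta)-1|\le\frac\varepsilon{27}\,\e^{\eta|W|^2/8}\qquad\text{for }W\in\W,\ \max_i|\zeta_i|\le\delta .
\end{equation}
These parameters depend only on $\beta$ and $\kappa$, and stay fixed until the end of the section.

For a form $\zeta$ vanishing off the interior edges of $\Lambda$ define
\[
\Xi(\zeta):=\int_{G(\Lambda)}\ \prod_{e\text{ interior}}g\big(\omega(e)+\zeta(e)\big)\prod_{t\in\Lambda}\Theta_N(\omega_t;\zeta_t)\De\omega .
\]
Let $Q'(w):=Q_{N\Lambda}(w)+\eta\|\bar w\|^2$. Integrating out the blocks as in Lemma~\ref{lem:coarse}, we see that the integrand of $\Xi(0)$ is proportional to the law of $\bar w$ under $\E_{G_N(\Lambda),Q'}$, and that for real $\zeta$
\begin{equation}\label{eq:Xi}
\Xi(\zeta)/\Xi(0)=\Theta_{G_N(\Lambda),Q'}(\iota\zeta).
\end{equation}

\begin{lemma}\label{lem:polymer}
$\Xi(\zeta)$ is the sum of $\prod K(X;\zeta)$ over families of pairwise compatible polymers, for weights with the following properties.
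\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{p:a} $K(X;\zeta)$ is an entire function of the values of $\zeta$ on the edges contained in cells of $X$. If these values have modulus at most $\delta$, then $|K(X;\zeta)|\le\varepsilon^{|X|}$.
\item\label{p:b} $K(X;\zeta+dv)=K(X;\zeta)$ for every real $v$ vanishing at the non-interior vertices of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $\mathrm d\omega$ integrates over $u(x)\in\R^2/\T$ and sums over $\omega(e)\in du(e)+\T$. Write each block factor as $1+(\Theta_N-1)$ and expand, which selects a set of triangles. On each interior edge that is not a side of a selected triangle, the sum over $\omega(e)$ gives $p(du(e)+\zeta(e))$. Write this as $1+(p-1)$ and expand again, which selects a set of edges.

The integral over $u$ now factorises over the connected components $X$ of the selected cells, with weights
\[
K(X;\zeta)=\int\sum_{\omega}\ \prod_{e\in E(X)}g\big(\omega(e)+\zeta(e)\big)\prod_{t\in X}\big(\Theta_N(\omega_t;\zeta_t)-1\big)\prod_{e\in X}\big(p(du(e)+\zeta(e))-1\big)\De u .
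\]
Here $E(X)$ is the set of interior sides of the triangles of $X$, and the sum is over $(\omega(e))_{e\in E(X)}$. Polymers that cannot arise get weight zero. Each edge lies in at most two triangles and each triangle has three sides, so \ref{p:a} follows from \eqref{eq:eta} and \eqref{eq:delta}. For \ref{p:b}, change variables from $(u,\omega)$ to $(u+v,\omega+dv)$ and use \eqref{eq:ext}.
\end{proof}

\subsubsection{Positional correlations}
Let $\cH_r$ be the set of triangles in the regular hexagon of side $r$ centred at the origin. By translation we may assume $x=0$. Let $r$ be the largest integer with $Nr<|y|$. For the upper bounds we may suppose $r\ge2$. We have $N\cH_r\subset\Lambda$, and $u(y)$ and $\theta_y$ vanish on the subgroup $G(N\cH_r)$ of $G(\Lambda)$.

\begin{proof}[Proof of \eqref{eq:pos}]
Modulo $2\pi$, the quantity $k\cdot(u(0)-u(y))$ is a linear functional of $w$, obtained by summing along a path. By Lemma~\ref{lem:gauss}\ref{g:d} the correlation is positive and at most $\E_{G_N(\cH_r),Q'}[\e^{\im k\cdot u(0)}]$.

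Insert $\e^{\im k\cdot u(0)}$ in the expansion of $\Xi(0)$ on $\cH_r$, and let $X_0$ be the polymer having $0$ as a vertex. If there is none, the term vanishes on integrating over $u(0)$. If all vertices of $X_0$ are interior, it vanishes too: adding a constant $a$ to $u$ on $X_0$ multiplies it by $\e^{\im k\cdot a}$. Otherwise $|X_0|\ge r$, and the modified weight of $X_0$ is still bounded by $\varepsilon^{|X_0|}$.

The polymer $X_0$ has at most $3|X_0|$ vertices. By Fact~\ref{fact:KP}, the sum over families compatible with $X_0$ therefore has modulus at most $\e^{3|X_0|}\,\Xi(0)$. So the correlation is at most
\[
\sum_{X_0\ni0,\ |X_0|\ge r}(\e^3\varepsilon)^{|X_0|}\le\e^{-r}.\qedhere
\]
\end{proof}

\subsubsection{Orientational correlations}
The main point is that turning the inner boundary of an annulus by a fixed angle costs a bounded free energy. Let $\cA_n:=\cH_{2n}\setminus\cH_n$. Choose a $(C/n)$-Lipschitz function $\alpha_n:\R^2\to[0,1]$ equal to $1$ on $\cH_n$ and to $0$ outside $\cH_{2n}$, and put
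\[
u_n(x):=\alpha_n(x)Jx,\qquad\xi_n:=N\iota(du_n).
\]
The form $\xi_n$ is the gradient of a displacement vanishing off the interior vertices of $N\cH_{2n}$. It equals $J$ on $N\cH_n$.

\begin{lemma}\label{lem:frank}
$\sup_{n\ge1}R_{N\cA_n}(\xi_n)<\infty$.
\end{lemma}

\begin{proof}
Let $\rho(e):=\alpha_n(x_e)J\vec e$, where $x_e$ is the midpoint of $e$, and let $\zeta:=du_n-\rho$. Each triple $\rho_t$ is within $C/n$ of a multiple of $J$, and $\iota J$ has zero energy. Hence $Q_{N\cA_n}(\iota\rho)\le C$. Since $R_{N\cA_n}$ is a nonnegative quadratic form bounded by $Q_{N\cA_n}$, it remains to bound $R_{N\cA_n}(\iota\zeta)$.

The form $\zeta$ is bounded and vanishes off the interior edges of $\cA_n$. By Lemma~\ref{lem:gauss}\ref{g:c}, \eqref{eq:Xi} and Fact~\ref{fact:KP},
\[
R_{N\cA_n}(\iota\zeta)\le-\frac{\mathrm d^2}{\mathrm d\tau^2}\Big|_{\tau=0}\log\Xi(\tau\zeta)\le\sum_\cC|\phi(\cC)|\,|k_\cC''(0)|,\qquad k_\cC(\tau):=\prod_{X\in\cC}K(X;\tau\zeta).
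\]
Termwise differentiation is allowed because the series converges uniformly for small complex $\tau$.

We claim that for every cluster in $\cA_n$ there is $v$, vanishing at its non-interior vertices, such that $|\zeta-dv|\le C|\cC|/n$ on its edges. If $|\cC|\ge n$, take $v=0$. Otherwise $\cC$ does not meet both boundary components of $\cA_n$. Pick a vertex $x_0$ of $\cC$, on the boundary if possible, and let $v(x):=u_n(x)-\alpha_n(x_0)Jx$. Then $v$ vanishes where required, and $(\zeta-dv)(e)=(\alpha_n(x_0)-\alpha_n(x_e))J\vec e$. This proves the claim.

By Lemma~\ref{lem:polymer}\ref{p:b} we may replace $\zeta$ by $\zeta-dv$ in $k_\cC$. Lemma~\ref{lem:polymer}\ref{p:a} and Cauchy's estimate then give
\[
|k_\cC''(0)|\le C\,(|\cC|/n)^2\,\varepsilon^{|\cC|}.
\]
The annulus has $O(n^2)$ vertices, so the sum over clusters is bounded by \eqref{eq:KP}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:ori}]
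Let $n$ run over the powers of two with $2n\le r$. The forms
\[
w=\sum_n(w_n+\tau_n\xi_n),\qquad w_n\in G(N\cA_n),\quad\tau_n\in\R,
\]
make up a closed subgroup of $G(N\cH_r)$, and the representation is unique. On $N\cA_n$ each summand other than the $n$-th is a multiple of $J$, which lies in the kernel of $Q$. On $N\cH_1$ this is true of all summands. So the energy splits. Under the Gaussian measure of this subgroup the $\tau_n$ are therefore independent, with densities proportional to
\[
h_n(\tau):=\Theta_{G(N\cA_n),Q_{N\cA_n}}(\tau\xi_n),
\]
and $\theta_0=\sum_n\tau_n$. By Lemma~\ref{lem:gauss}\ref{g:d}, the correlation is at most $\prod_n\gamma_n$, where $\gamma_n:=\E[\cos6\tau_n]>0$.

Inequality \eqref{eq:RSD} gives
\[
h_n(\tau+\pi/6)+h_n(\tau-\pi/6)\ge2h_n(\pi/6)\,h_n(\tau).
\]
Multiplying by $1+\cos6\tau$ and integrating, we get $1-\gamma_n\ge h_n(\pi/6)(1+\gamma_n)$. By Lemma~\ref{lem:gauss}\ref{g:b} and Lemma~\ref{lem:frank}, $h_n(\pi/6)\ge c$. Hence $\gamma_n\le1-c$ for each of the $\lfloor\log_2r\rfloor$ values of $n$, and the upper bound follows.

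For the lower bound, recall that the kernel of $Q$ is $\R J$. So the angles $w(e)\cdot J\vec e$ of two sides of a triangle $t$ differ by at most $CQ(w_t)^{1/2}$. The Dirichlet energy of $(\theta_x)_{x\in\T}$ is thus at most $CQ_\Lambda(w)$, for all $w$ in the span of $G(\Lambda)$. The effective resistance between $x$ and $y$ in $\T$ is at most $C\log|x-y|$, and so
\[
(\theta_x-\theta_y)^2\le C\log|x-y|\;Q_\Lambda(w).
\]
Items \ref{g:e} and \ref{g:d} of Lemma~\ref{lem:gauss} finish the proof.
\end{proof}

\section{Convergence of the stress function in the melted phase}\label{sec:airy}

\subsection{Description of the limiting field}
Let $D\subset\R^2$ be bounded and open. We give $H^2_0(D)$ the norm $\|\Delta v\|_{L^2}$ and its dual $H^{-2}(D)$ the dual norm $\|\cdot\|_{-2}$. The continuum membrane model on $D$ is the continuous centred Gaussian field $\Psi$ whose covariance is the Green's function of $\Delta^2$ in $H^2_0(D)$; see \cite{CDH}. Equivalently, $(\Psi,f)$ has variance $\|f\|_{-2}^2$ for each finite combination $f$ of point masses.

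For $v:\T\to\R$ and $e=(x,x+e_i)$, with $\{i,j,k\}=\{1,2,3\}$, define the mixed second difference
\[
Mv(e):=v(x-e_j)+v(x-e_k)-v(x)-v(x+e_i).
\]
Each first difference along one of $e_1,e_2,e_3$ is minus a sum of translates of the other two. Hence, for finitely supported $v$, the norm $\|Mv\|$ is equivalent to the $\ell^2$ norm of all second differences of $v$.

The adjoint $M^*s(x)$ is the sum of the elongations on the rim of the unit hexagon around $x$, minus their sum on its spokes. Let $\vec e_{t,x}$ be the side of $t$ opposite to $x$, directed counterclockwise. Expanding the Burgers vectors one finds
\begin{equation}\label{eq:incomp}
M^*s(x)=\sum_{t\ni x}q_t\cdot\vec e_{t,x}\in\tfrac12\Z .
\end{equation}
Thus $M^*s$ is a discrete curl of the dislocation density.

Let $V_n$ be the set of $x\in\T$ at distance more than $3$ from $\R^2\setminus nD$. The \emph{Airy stress function} of the region $nD$ is the solution $\chi_n$ of
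\[
\begin{cases}
M^*M\chi_n(x)=M^*s(x),&x\in V_n,\\
\chi_n(x)=0,&x\notin V_n.
\end{cases}
\]
As in \cite{MS} we interpolate with splines. Let $\psi(y_1e_1+y_2e_2):=\psi_0(y_1)\psi_0(y_2)$, where $\psi_0$ is the threefold convolution of the indicator of $[-1/2,1/2]$, and set
\[
\Psi_n(y):=\frac\lambda n\sum_{x\in V_n}\chi_n(x)\,\psi(ny-x),\qquad\lambda:=\Big(\frac{3\sqrt3\,\beta}8\Big)^{1/2}.
\]

\begin{theorem}[Scaling limit of the stress function]\label{thm:airy}
Suppose that $B=\mu=0$. Let $\Lambda_n$ be any finite set of triangles containing all those that meet $nD$. Under $\prob_{\Lambda_n}$, the field $\Psi_n$ converges in distribution to $\Psi$ in $C(\overline D)$. In particular $\max\Psi_n$ converges in distribution to $\max\Psi$.
\end{theorem}

\subsection{Proof of the scaling limit (Theorem~\ref{thm:airy})}
Tightness comes from the stability of the difference scheme $M^*M$. The marginals are identified from its consistency and from the vanishing of the moduli. Constants may now depend on $D$ and on the test function.

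\subsubsection{Tightness}
The function $M\chi_n$ is an orthogonal projection of $s$, so
\begin{equation}\label{eq:proj}
\|M\chi_n\|^2\le\|s\|^2\le Q_{\Lambda_n}(w)/\beta .
\end{equation}
The field $\Psi_n$ lies in $H^2_0(D)$. Its second derivatives are spline interpolations of second differences of $\chi_n$, which gives $\|\Delta\Psi_n\|_{L^2}\le C\|M\chi_n\|$. By Lemma~\ref{lem:gauss}\ref{g:e}, for all $f\in H^{-2}(D)$,
\begin{equation}\label{eq:stab}
\E\big[\e^{(\Psi_n,f)}\big]\le\e^{C\|f\|_{-2}^2},\qquad\E\big[(\Psi_n,f)^2\big]\le C\|f\|_{-2}^2 .
\end{equation}
The Sobolev embedding gives $\|\delta_y-\delta_{y'}\|_{-2}^2\le C|y-y'|$. Hence
\[
\E\big[|\Psi_n(y)-\Psi_n(y')|^{6}\big]\le C|y-y'|^3 .
\]
Since $\Psi_n$ vanishes outside $D$, Kolmogorov's criterion on a square containing $D$ proves tightness.

\subsubsection{Convergence of the marginals}
Fix $v\in C_c^\infty(D)$ and put $v_n(x):=nv(x/n)$. Write $\partial_i:=e_i\cdot\nabla$. From $\sum_i\partial_i=0$ and $\sum_i\partial_i^2=\frac32\Delta$ we get $\sum_{j<k}\partial_j^2\partial_k^2=\frac9{16}\Delta^2$. Taylor's formula gives, for $\vec e=e_i$,
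\begin{equation}\label{eq:consist}
Mv_n(e)=-\frac1n\,\partial_j\partial_kv\Big(\frac{x_e}n\Big)+O(n^{-2}),\qquad M^*Mv_n(x)=\frac9{16n^3}\,\Delta^2v\Big(\frac xn\Big)+O(n^{-4}).
\end{equation}
The area per vertex is $\sqrt3/2$, so $\beta\|Mv_n\|^2\to\lambda^2\|\Delta v\|_{L^2}^2$.

\begin{proposition}\label{prop:marginal}
The variable $\beta\la Mv_n,s\ra$ converges in distribution, and with its second moment, to a centred Gaussian of variance $\lambda^2\|\Delta v\|_{L^2}^2$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the field of symmetric matrices defined by $e_i\cdot\Sigma e_i=-\partial_j\partial_kv$, and let $\zeta_n(e):=n^{-1}\Sigma(x_e/n)\vec e$. The elongations of $\zeta_n$ equal $Mv_n+O(n^{-2})$, and its sums around triangles are $O(n^{-2})$. Both errors are supported on $O(n^2)$ cells. Hence $Q_{\Lambda_n}(\zeta_n)\to\lambda^2\|\Delta v\|_{L^2}^2$, and by Lemma~\ref{lem:gauss}\ref{g:e}
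\[
\beta\la Mv_n,s\ra-Q_{\Lambda_n}(w,\zeta_n)\to0\quad\text{in }L^2 .
\]

Fix $N$ and consider the $O(n^2/N^2)$ blocks $Nt$ that meet the support of $\zeta_n$. For large $n$ they lie in $\Lambda_n$. On each of them $\zeta_n=F_t/n+O(N/n^2)$, for a matrix $F_t$ with $|F_t|\le C$. Apply Lemma~\ref{lem:gauss}\ref{g:c} to the subgroup $\prod_tG(Nt)$. With \eqref{eq:SN} and Lemma~\ref{lem:gauss}\ref{g:b} we obtain
\[
R_{\Lambda_n}(\zeta_n)\le\sum_tR_{Nt}(\zeta_n)\le\sum_t\Big(\frac{2N^2}{n^2}S_N(F_t)+\frac{CN^4}{n^4}\Big)\le C\sup_{|F|\le1}S_N(F)+\frac{CN^2}{n^2}.
\]
Let $n\to\infty$ and then $N\to\infty$. Since $S=0$, we get $R_{\Lambda_n}(\zeta_n)\to0$. So $\Theta_{G(\Lambda_n),Q_{\Lambda_n}}(\tau\zeta_n)\to1$ for every real $\tau$, by Lemma~\ref{lem:gauss}\ref{g:b}. By \eqref{eq:theta} this means that
\[
\E\big[\e^{-\tau Q_{\Lambda_n}(w,\zeta_n)}\big]\to\exp\big(\tau^2\lambda^2\|\Delta v\|_{L^2}^2/2\big).\qedhere
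\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:airy}]
For large $n$ the function $v_n$ is supported in $V_n$, so $\la Mv_n,s\ra=\la M^*Mv_n,\chi_n\ra$. Since $\int\psi=\sqrt3/2$, \eqref{eq:consist} yields
\[
(\Psi_n,\Delta^2v)=\frac\beta\lambda\la Mv_n,s\ra+\la\chi_n,r_n\ra,\qquad\|r_n\|\le Cn^{-3}.
\]
Two applications of the discrete Poincar\'e inequality give $\|\chi_n\|\le Cn^2\|M\chi_n\|$. By \eqref{eq:proj} and Lemma~\ref{lem:gauss}\ref{g:e}, the last term has variance $O(n^{-2})$.

Proposition~\ref{prop:marginal} now shows that $(\Psi_n,f)$ converges to a centred Gaussian of variance $\|f\|_{-2}^2$ whenever $f\in\Delta^2C_c^\infty(D)$. Such $f$ are dense in $H^{-2}(D)$, so by \eqref{eq:stab} the same holds for every $f\in H^{-2}(D)$. Finite combinations of point masses give the convergence of the finite-dimensional distributions. Together with tightness this proves the theorem.
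\end{proof}

\subsection{Proof of the existence of the melting point (Corollary~\ref{cor:melting})}\label{sec:cor}
Identify $\T$ with $\Z^2$ through the basis $e_1,e_2$, and let $\Delta_1$ be the unnormalised nearest-neighbour Laplacian of $\Z^2$. Since $\|\Delta_1m\|$ is the norm of the discrete Hessian of $m$, there is an absolute constant $C_1\ge1$ such that $C_1^{-1}\|\Delta_1m\|^2\le\|Mm\|^2\le C_1\|\Delta_1m\|^2$ for finitely supported $m$.

\begin{fact}[{\cite[Theorem~2.7]{CDH26}}]\label{fact:CDH}
For every $\epsilon\in(0,1)$ there is $\gamma_\epsilon>0$ with the following property. Let $0<\gamma<\gamma_\epsilon$ and $V=[-L,L]^2\cap\Z^2$. Let $m\in\Z^V$, extended by zero, have law proportional to $\exp(-\gamma\|\Delta_1m\|^2/2)$. Then for all real $v$ supported in $V$,
\[
\E\big[\la m,\Delta_1^2v\ra^2\big]\ge\frac{\|\Delta_1v\|^2}{(1+\epsilon)\gamma}.
\]
\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor:melting}]
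By Lemma~\ref{lem:gauss}\ref{g:c}, $S$ is nondecreasing in $\beta$ and $\kappa$. By \eqref{eq:SN} it is an infimum of continuous functions of these parameters. Since $Y$ is continuous and nondecreasing in $(B,\mu)$, the set of $\beta$ with $Y\ge16\pi$ is empty or a closed half-line. Off this set the crystal has melted, by Theorem~\ref{thm:main}(ii). Theorem~\ref{thm:main}(i) gives $Y<2\beta/\sqrt3$, so the set does not contain $8\sqrt3\,\pi$.

It remains to exclude melting for large $\beta$. Take $v\ne0$ and $v_n$ as above, a box $V$ containing the support of $v_n$, and $\Lambda_n$ so large that all edges within distance $2$ of $V$ are interior. For $m\in\R^V$ put $\ell_m(w):=\la Mm,s\ra$. The map $m\mapsto\ell_m$ is injective. By \eqref{eq:incomp} it sends $4\pi\Z^V$ into $G(\Lambda_n)^\perp$, and
\[
Q_{\Lambda_n}^*(\ell_m)\le\|Mm\|^2/\beta\le A(m):=C_1\|\Delta_1m\|^2/\beta .
\]
So \eqref{eq:poisson} and Lemma~\ref{lem:gauss}\ref{g:c} give $\E_{\Lambda_n}[\ell_{v_n}^2]\le R_{4\pi\Z^V,A}(v_n)$.

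Apply Fact~\ref{fact:CDH} with $\epsilon=1/(2C_1^2)$ and $\gamma=16\pi^2C_1/\beta$, which is allowed for large $\beta$. We obtain
\[
\E_{\Lambda_n}[\ell_{v_n}^2]\le\Big(1-\frac1{1+\epsilon}\Big)A(v_n)\le\frac{\|Mv_n\|^2}{2\beta}.
\]
If the crystal had melted, the left-hand side would be asymptotic to $\|Mv_n\|^2/\beta$, by Proposition~\ref{prop:marginal}. Hence it has not melted.
\end{proof}

\appendix

\section{Quantitative estimate on the discrete approximation of a dislocation}\label{app}

We construct the trial forms used in \eqref{eq:trial}. The continuum solution is the classical edge dislocation \cite{HL}. As in \cite[Appendix~A]{CDH}, we restrict it to the lattice and estimate separately the error in the bulk and the cost of imposing the discrete boundary values.

\begin{lemma}\label{lem:dislocation}
Let $B,\mu\ge0$, and define $S$ and $Y$ as in Theorem~\ref{thm:main}. Let $L\ge10$, and let $t_0$ be an upward triangle of $T_L$ whose centre is at distance at least $L/10$ from the boundary. There is $\xi\in\Omega_L(W^0)$ with $\xi_{t_0}=W^0$, with $b(\xi_t)=0$ for $t\ne t_0$, and with
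\[
\frac12\sum_{t\ne t_0}S(\xi_t)\le\frac Y{8\pi}\log L+C,
\]
where $C$ depends only on $B$ and $\mu$.
\end{lemma}

\begin{proof}
Identify $\R^2$ with $\mathbb C$, so that $e_1=1$. Let $\rho:=B/(2B+2\mu)$, or $\rho:=0$ if $B=\mu=0$. Consider the multivalued displacement
\[
u_*(z):=\frac1{2\pi\im}\Big((1-\rho)\log z-\rho\log\bar z+\rho\,\frac z{\bar z}\Big).
\]
It increases by $e_1$ along a counterclockwise loop around $0$. Its Jacobian matrix $U$ is single-valued, smooth away from $0$ and homogeneous of degree $-1$. For $z=|z|\e^{\im\vartheta}$,
\[
\tr U=2\operatorname{Re}\partial_zu_*=-\frac{(1-2\rho)\sin\vartheta}{\pi|z|},\qquad|U^\circ|^2=2|\partial_{\bar z}u_*|^2=\frac{2\rho^2\cos^2\vartheta}{\pi^2|z|^2}.
\]
Therefore
\begin{equation}\label{eq:cont}
\frac12\int_{1<|z|<L}\Big(B(\tr U)^2+2\mu|U^\circ|^2\Big)=\frac{B(1-2\rho)^2+4\mu\rho^2}{2\pi}\log L=\frac Y{8\pi}\log L .
\end{equation}

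Place the origin at the centre of $t_0$, and let $z_t$ be the centre of $t$. Let $\xi'(e)$ be the increment of $u_*$ along $e$. Then $b(\xi'_{t_0})=e_1$. For $t\ne t_0$ we have $b(\xi'_t)=0$ and, by Taylor's formula, $\xi'_t=U(z_t)+O(|z_t|^{-2})$.

We first correct the boundary values. On the side of $T_L$ parallel to $e_i$, the differences $\xi'(e)-W^0_i/L$ are $O(1/L)$. Their sum around the whole boundary is zero. So they are the increments of a function $u_1$ on the boundary vertices, which is $(C/L)$-Lipschitz for the Euclidean distance. Extend $u_1$ to a $(C/L)$-Lipschitz function on $T_L$.

Next we correct the core. The triple $(\xi'-du_1)_{t_0}-W^0$ is bounded and has $b=0$. It thus equals $(du_2)_{t_0}$ for a bounded $u_2$ supported on the three vertices of $t_0$, which are interior.

The form $\xi:=\xi'-du_1-du_2$ has the required values on the boundary and on $t_0$. For $t\ne t_0$,
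\[
\xi_t=U(z_t)+O\big(|z_t|^{-2}+L^{-1}\big),\qquad S(\xi_t)=S(U(z_t))+O\big(|z_t|^{-3}+L^{-1}|z_t|^{-1}\big).
\]
The errors in the second formula have a bounded sum over $T_L\setminus\{t_0\}$. Each triangle has area $\sqrt3/4$, so $S(U(z_t))$ is the integral of $B(\tr U)^2+2\mu|U^\circ|^2$ over $t$, up to $O(|z_t|^{-3})$. Since $T_L\subset\{|z|<L\}$, the lemma follows from \eqref{eq:cont}.
\end{proof}

\end{document}
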